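\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[The Littlewood conjecture for quadratic irrationals]{The Littlewood conjecture for quadratic irrationals over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Littlewood conjecture for pairs of quadratic Laurent series over a finite field of odd characteristic. Suppose one of the two series generates a field of genus zero. We prove the conjecture, with a power saving, whenever the characteristic is large in terms of the genus of the other series. In every odd characteristic we prove it when the pair generates an ordinary field or a field of genus at most one. The proofs use finite reflection groups, difference Galois theory and vector bundles on elliptic curves. We also show that an algebraic series of degree prime to the characteristic satisfies the conjecture together with almost every quadratic irrational.
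\end{abstract}

\maketitle

\section{Introduction}

The Littlewood conjecture says that for real $\alpha,\beta$ the product of linear forms $x_0(\alpha x_0-x_1)(\beta x_0-x_2)$ takes arbitrarily small values at integer points with $x_0\neq0$. It holds for pairs from a cubic field \cite{CSD}, and the exceptions have Hausdorff dimension zero \cite{EKL}. It is open for the pair $(\sqrt2,\sqrt3)$.

We consider pairs of quadratic irrationals over function fields. Let $\F$ be a finite field with $q$ elements and characteristic $p$. Let $\K=\F((t^{-1}))$, with the absolute value given by $|t|=q$. We write $\|\gamma\|$ for the distance from $\gamma\in\K$ to $\F[t]$. The conjecture for $\alpha,\beta\in\K$ is
\begin{equation}\label{eq;LC}
\inf_{0\neq Q\in\F[t]}|Q|\,\|Q\alpha\|\,\|Q\beta\|=0 .
\end{equation}
It is open for every finite field. Some neighbouring statements fail in this setting. The $t$-adic variant is false in odd characteristic \cite{ANL,LS}, and the diagonal group can have bounded orbits that are not closed \cite{HS}. On the positive side, de Mathan proved \eqref{eq;LC} for all pairs of quadratic series when $p=2$. See \cite{AB} for an account of this result and of the special algebraic pairs known in other characteristics.

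A pair $(\alpha,\beta)$ is \emph{very well multiplicatively approximable} (VWMA) if there is $\delta>0$ such that
\[
|Q|\,\|Q\alpha\|\,\|Q\beta\|\le |Q|^{-\delta}
\]
for infinitely many $Q\in\F[t]$. This is much stronger than \eqref{eq;LC}. By Schmidt's theorem \cite{Schmidt}, its real analogue fails for all algebraic $\alpha,\beta$ with $1,\alpha,\beta$ linearly independent.

Among the quadratic extensions of $\F(t)$ in $\K$, those of genus zero have the least discriminant. Their norm forms are extremal products of two linear forms, see Guo, Liu and Shi \cite{GLS}. They thus play the role of $\mathbb Q(\sqrt5)$. Our main result pairs such a field with a second quadratic field of any genus.

\begin{thm}\label{thm;main}
Suppose $p$ is odd. Let $\alpha,\beta\in\K$ be quadratic over $\F(t)$, with $\F(t,\alpha)$ of genus zero, and let $g$ be the genus of $\F(t,\alpha,\beta)$. Then $(\alpha,\beta)$ is VWMA, and so satisfies \eqref{eq;LC}, in each of the following cases:
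\begin{enumerate}[label=\textup{(\roman*)}]
\item $p\ge p_0(g)$, where $p_0(g)$ depends only on $g$;
\item $\F(t,\alpha,\beta)$ is ordinary, i.e.\ its Jacobian has $p$-rank $g$.
\end{enumerate}
\end{thm}

If $\beta=\sqrt B$ with $B\in\F[t]$, then $g<\deg B$. So (i) covers all $B$ of a given degree, over all finite fields of large characteristic. For small $g$ no condition is needed.

\begin{thm}\label{thm;small}
Suppose $p$ is odd. If $\alpha,\beta\in\K$ are quadratic over $\F(t)$ and $\F(t,\alpha,\beta)$ has genus at most one, then $(\alpha,\beta)$ is VWMA. In particular this holds for $(\sqrt A,\sqrt B)$ whenever $A$ and $B$ are monic squarefree polynomials of degree two.
\end{thm}

To prove these theorems we expand $\beta$ in powers of a unit of $\F(t,\alpha)$. One sufficiently long palindrome in this expansion is amplified by the Frobenius map into a sequence of very good approximations. The blocks of the expansion are generated by $p$ twisted Hasse--Witt matrices. If one of them is invertible and there is no palindrome, the blocks turn out to be the centres of a finite group generated by pseudo-reflections. The classification of such groups leaves one exceptional case, which we settle with vector bundles on an elliptic curve. For large $p$ we find an invertible matrix by computing a difference Galois group.

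For quadratic fields of arbitrary genus we have a statistical result, in which $\beta$ need not be quadratic. For nonconstant $X\in\F[t]$ let $k_X=\F(t,u)$, where $u\in\K$ satisfies $u+u^{-1}=X$. By the unit theorem, every quadratic extension of $\F(t)$ in $\K$ has this form. A set of polynomials has density zero if it has $o(q^n)$ elements of degree less than $n$.

\begin{thm}\label{thm;typical}
Let $p$ be any prime, and let $\beta\in\K$ be algebraic over $\F(t)$ of degree prime to $p$. For all $X$ outside a set of density zero, $(\alpha,\beta)$ is VWMA for every $\alpha\in k_X$.
\end{thm}

Finally, for quadratic pairs the power saving is automatic once \eqref{eq;LC} holds, and a single approximation certifies it.

\begin{thm}\label{thm;equivalent}
Suppose $p$ is odd. Let $\alpha=\sqrt A$ and $\beta=\sqrt B$, where $A\neq B$ are monic squarefree polynomials of positive even degree. The following are equivalent:
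\begin{enumerate}[label=\textup{(\roman*)}]
\item $(\alpha,\beta)$ satisfies \eqref{eq;LC};
\item $|Q|\,\|Q\alpha\|\,\|Q\beta\|<|AB|^{-3}$ for some nonzero $Q\in\F[t]$;
\item $(\alpha,\beta)$ is VWMA.
\end{enumerate}
\end{thm}

These results fall short of \eqref{eq;LC} for all quadratic pairs. Two cases remain: fields that both have positive genus, and certain non-ordinary pairs in small characteristic. We also give no explicit value for $p_0(g)$.

Amplification by Frobenius goes back to Mahler \cite{Mahler}, and de Mathan \cite{dM} used it for simultaneous approximation. Theorem \ref{thm;equivalent} is in the same spirit. The use of semistability in Diophantine approximation comes from \cite{FW}. Groups generated by companion matrices are familiar from hypergeometric monodromy \cite{BH}. The computation in Section \ref{sec;large} follows Katz's method for the corresponding $\ell$-adic groups \cite{KatzCE}, with valuation growth at finite singularities \cite{vH} as the local input.

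\section{Vector bundles on biquadratic curves}\label{sec;bundles}

In this section we prove Theorem \ref{thm;equivalent} and treat genus one for $p\ge5$. We begin with some reductions that are used throughout.

\begin{lem}\label{lem;reduce}
Let $\alpha,\beta\in\K$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $(\alpha,\beta)$ is VWMA, so are $(\beta,\alpha)$ and $(r\alpha+s,\beta)$ for $r,s\in\F(t)$.
\item If $(\alpha,\beta)$ is VWMA, so is $(\alpha(X),\beta(X))$ for nonconstant $X\in\F[t]$.
\item If $(\alpha,\beta)$ is VWMA over a finite extension of $\F$, it is VWMA over $\F$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), multiply $Q$ by a common denominator of $r$ and $s$. For (ii), use $|\gamma(X)|=|\gamma|^{\deg X}$. For (iii), write $Q=\sum\omega_iQ_i$, where $(\omega_i)$ is a basis of the extension and $Q_i\in\F[t]$. Then $|Q|=\max|Q_i|$ and $\|Q\gamma\|=\max\|Q_i\gamma\|$ for $\gamma\in\K$. So we may replace $Q$ by a $Q_i$ of largest degree.
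\end{proof}

The pair $(\alpha,\alpha)$ is VWMA by Dirichlet's theorem. Hence so is any pair from one quadratic field. Until the end of Section \ref{sec;large} we therefore assume that $p$ is odd and that $\alpha=\sqrt A$, $\beta=\sqrt B$ are as in Theorem \ref{thm;equivalent}, with leading coefficient $1$.

Let $Y$ be the smooth projective curve with function field $k=\F(t,\alpha,\beta)$, and let $g$ be its genus. There are four rational points of $Y$ above $\infty$. Let $D$ be their sum, and let $y_0$ be the one given by $k\subset\K$. For $y$ in $D$, let $\epsilon_1(y),\epsilon_2(y)\in\{\pm1\}$ be the values at $y$ of $\alpha t^{-\deg A/2}$ and $\beta t^{-\deg B/2}$.

For integers $a,b\ge0$ let $E_{a,b}\subset\cO_Y^3$ be the sheaf of triples $(f_0,f_1,f_2)$ with
\[
\operatorname{ord}_y(f_1-\epsilon_1(y)f_0)\ge a,\qquad \operatorname{ord}_y(f_2-\epsilon_2(y)f_0)\ge b
\]
at each $y$ in $D$. The twist $E_{a,b}(MD)$ has determinant $\cO_Y((3M-a-b)D)$, and at $y$ it has the frame
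\begin{equation}\label{eq;frame}
t^M(1,\epsilon_1(y),\epsilon_2(y)),\qquad t^{M-a}(0,1,0),\qquad t^{M-b}(0,0,1).
\end{equation}
It follows that $\Fr^*E_{a,b}=E_{qa,qb}$, where $\Fr$ is the $q$-power Frobenius of $Y$.

Let $\Delta=\operatorname{Gal}(k/\F(t))$, and let $\chi_1,\chi_2$ be the characters by which it acts on $\alpha,\beta$. The action
\[
\tau(f_0,f_1,f_2)=(\tau f_0,\ \chi_1(\tau)\tau f_1,\ \chi_2(\tau)\tau f_2)
\]
preserves each $E_{a,b}$. The invariant triples that are regular outside $D$ are the triples $(Q,\alpha P_1,\beta P_2)$ with $Q,P_1,P_2\in\F[t]$.

\begin{lem}\label{lem;unstable}
If $E_{a,b}$ is not semistable for some $a,b$ with $a\le2b$ and $b\le2a$, then $(\alpha,\beta)$ is VWMA.
\end{lem}

\begin{proof}
Let $W\subset E_{a,b}$ be the maximal destabilizing subbundle. It is $\Delta$-invariant by uniqueness. Write its slope as $-4\theta$, so that
\[
0\le\theta<(a+b)/3\le\min\{a,b\}.
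\]
Let $N=q^j$ and $M=\lceil\theta N\rceil+g$. By the Riemann--Roch theorem, $(\Fr^{j*}W)(MD)$ has a nonzero section. We may take it to be an eigenvector of $\Delta$. After multiplication by one of $1,\alpha,\beta,\alpha\beta$ it becomes an invariant triple $(Q,\alpha P_1,\beta P_2)$. The conditions at $y_0$ give
\[
|Q|\ll q^{\theta N},\qquad |Q\alpha-AP_1|\ll q^{(\theta-a)N},\qquad |Q\beta-BP_2|\ll q^{(\theta-b)N},
\]
with constants independent of $N$. The last two bounds tend to zero. So $Q\neq0$ for large $N$, and $|Q|\to\infty$ because $\alpha$ is irrational. The product of the three bounds is $q^{(3\theta-a-b)N}$, and $3\theta-a-b<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;equivalent}]
Clearly (iii) implies (i), and (i) implies (ii). Assume (ii). Put $d=\deg Q$ and $h=\deg AB$, and write
\[
\|Q\alpha\|=|Q\alpha-P_1|=q^{-a'},\qquad \|Q\beta\|=|Q\beta-P_2|=q^{-b'}.
\]
Then $a'+b'>d+3h$. From $|Q^2A-P_1^2|\ge1$ we get $a'\le d+h/2$, and similarly $b'\le d+h/2$. Hence $a',b'>2h$. So $a=d+a'$ and $b=d+b'$ satisfy $a\le2b$ and $b\le2a$.

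The invariant triple $AB\,(Q,P_1/\alpha,P_2/\beta)$ is a section of $E_{a,b}((d+h)D)$, as one checks at $y_0$. This bundle has degree $4(d+3h-a'-b')<0$, so it is not semistable. Lemma \ref{lem;unstable} gives (iii).
\end{proof}

The bundle $E_{1,0}$ has degree $-4$ and contains $\cO_Y\cdot(0,0,1)$, so it is not semistable. It lies outside the range of Lemma \ref{lem;unstable}. In genus one we can find a twist of it inside that range.

\begin{prop}\label{prop;elliptic}
If $g=1$ and $p\ge5$, then $(\alpha,\beta)$ is VWMA.
\end{prop}

\begin{proof}
Put $N_j=q^{2j}$ and $M_j=2(N_j-1)/3\in\Z$. The bundles $E^{(j)}=E_{N_j,N_j}(M_jD)$, $j\ge0$, all have determinant $\cO_Y(-2D)$. By Lemma \ref{lem;unstable} we may assume that they are semistable. They have rank $3$ and degree $-8$, so they are geometrically stable. On an elliptic curve, a stable bundle of coprime rank and degree is determined by its rank and determinant \cite{Atiyah}. Since $\operatorname{Hom}$ commutes with extension of scalars, there is a nonzero map $\psi\colon E^{(0)}\to E^{(1)}$ over $\F$, and it is an isomorphism.

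Pulling back $\psi$ by $\Fr^{2j}$ and twisting gives an isomorphism $E^{(j)}\to E^{(j+1)}$. In the frames \eqref{eq;frame}, its matrix at $y$ is obtained from that of $\psi$ by raising each entry to the power $N_j$. So its value $\psi(y)\in\GL_3(\F)$ does not depend on $j$. For $j=|\GL_3(\F)|$, the composite $E^{(0)}\to E^{(j)}$ therefore has the identity matrix as its value at every $y$ in $D$.

Enlarge both bundles at each $y$ by adjoining $t$ times the third frame vector. The isomorphism extends, and gives
\[
E_{1,0}\cong E_{N_j,N_j-1}(M_jD).
\]
Thus $E_{N_j,N_j-1}$ is not semistable, and Lemma \ref{lem;unstable} applies.
\end{proof}

\section{Symmetric windows and reflection groups}\label{sec;windows}

Here we prove Theorem \ref{thm;main}(ii) and Theorem \ref{thm;small}. Suppose $\F(t,\alpha)$ has genus zero, so $\deg A=2$. By Lemma \ref{lem;reduce} we may extend $\F$ and make an affine change of variable so that $A=t^2-4$. Write $t=z+z^{-1}$ with $|z|=q^{-1}$. Then $\K=\F((z))$ and $\alpha=z^{-1}-z=t-2z$. The ring $\F[t]$ consists of the Laurent polynomials invariant under $z\mapsto z^{-1}$.

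Factor $B=B_0B_1$ into monic polynomials, where $B_0$ divides $t^2-4$ and $B_1$ is prime to $t^2-4$. Put $m=\deg B_1\ge1$ and $G=z^mB_1(z+z^{-1})$. Then $G$ is \emph{admissible of degree $2m$}, by which we mean that
\[
G\text{ is squarefree},\qquad G(0)=1,\qquad z^{2m}G(z^{-1})=G(z).
\]
Since $t\pm2=z^{-1}(1\pm z)^2$, we have
\begin{equation}\label{eq;beta}
\beta/B_1=\rho_0(z)\,G^{-1/2},
\end{equation}
where $\rho_0$ is a power of $z$ times one of $1$, $1+z$, $1-z$, $1-z^2$. So $Y$ is the curve $y^2=G(z)$, and $g=m-1$.

For any admissible $G$ of degree $2m$ write
\[
G^{-1/2}=\sum_n c_nz^n,\qquad H=G^{(p-1)/2}=\sum_nh_nz^n,
\]
where $c_0=1$ and $c_n=h_n=0$ for $n<0$. We have $h_n=h_{m(p-1)-n}$. The identity $G^{-1/2}=H\cdot(G^{-1/2})^p$ gives
\begin{equation}\label{eq;refine}
c_n=\sum_l h_{n-pl}\,c_l^{\,p}.
\end{equation}
An interval of integers $[i,j]$ is a \emph{symmetric window} for $G$ if $i\ge1-m$, it has at least $m$ elements, and there is a sign $\epsilon$ with $c_{i+l}=\epsilon c_{j-l}$ for $0\le l\le j-i$. We call $G$ \emph{exceptional} if $p\ge5$ and $G=G_1(z^e)$ for some $e\ge1$ and some $G_1$ of degree $4$.

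\begin{lem}\label{lem;amplify}
Suppose $G$ has a symmetric window. Then there are integers $0\le a<b$ such that $[aN-m+1,\,bN-1]$ is a symmetric window for every power $N$ of $p$. If $G(z^e)$ is admissible, it also has a symmetric window.
\end{lem}

\begin{proof}
Write the given window as $[i,j]=[a-m+1,\,b-1]$. Let $n\in[pa-m+1,\,pb-1]$. Only indices $l\in[i,j]$ contribute to \eqref{eq;refine}. The reflections
\[
n\mapsto p(i+j)+m(p-1)-n,\qquad l\mapsto i+j-l
\]
preserve the two intervals and leave $h_{n-pl}$ unchanged. So the new interval is a symmetric window, and we iterate. For the last claim, multiply the endpoints of a long window by $e$.
\end{proof}

\begin{lem}\label{lem;window}
If the polynomial $G$ attached to $(\alpha,\beta)$ has a symmetric window or is exceptional, then $(\alpha,\beta)$ is VWMA.
\end{lem}

\begin{proof}
Suppose $G$ has a symmetric window. Take $a,b,N$ as in Lemma \ref{lem;amplify}, and put $\beta'=\beta/B_1$. Multiplication of a series by $1+z$, $1-z$ or $1-z^2$ preserves a symmetry of its coefficients on an interval, up to a loss of two terms. The centre moves by $1/2$, $1/2$ or $1$ respectively, and the sign changes in the last two cases. By \eqref{eq;beta} we can thus choose $\rho\in\{1,1+z,1-z,1-z^2\}$ and an integer $n=(a+b)N/2+O(1)$ such that
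\[
z^{-n}\rho\beta'=\sum_lf_lz^l\quad\text{with}\quad f_l=f_{-l}\ \text{ for }\ |l|\le N/2-O(1).
\]
Modulo $\F[t]$ this series equals $\sum_{l\ge1}(f_l-f_{-l})z^l$.

Let $Q=z^{-n}\rho(z)+z^n\rho(z^{-1})\in\F[t]$. For large $N$ we get $|Q|=q^n$ and $\|Q\beta'\|\ll q^{-N/2}$. Comparing $Qz$ with $z^{1-n}\rho(z)+z^{n-1}\rho(z^{-1})\in\F[t]$ gives $\|Q\alpha\|\ll q^{-n}$. Hence
\[
|Q|\,\|Q\alpha\|\,\|Q\beta'\|\ll|Q|^{-1/(a+b)},
\]
and Lemma \ref{lem;reduce} applies.

Now suppose $p\ge5$ and $G=G_1(z^e)$ with $\deg G_1=4$. Then $B_1=B_2(X)$, where $X=z^e+z^{-e}\in\F[t]$ and $B_2$ is a monic squarefree quadratic prime to $t^2-4$. Since $m$ is even, $B_0$ is $1$ or $t^2-4$. The pair $(\sqrt{t^2-4},\sqrt{B_0B_2})$ is VWMA by Proposition \ref{prop;elliptic}. Substitute $X$ for $t$. As $\sqrt{X^2-4}$ is a polynomial multiple of $\alpha$, Lemma \ref{lem;reduce} completes the proof.
\end{proof}

For $0\le k<p$ define the $m\times m$ matrix
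\[
M_k=(h_{k-i+pj})_{0\le i,j<m}.
\]
The first column of $M_0$ is $(1,0,\dots,0)^{\mathrm{tr}}$. The complementary block is, up to transposition, the Cartier--Manin matrix of $y^2=G(z)$. So $M_0$ is invertible if and only if this curve is ordinary \cite{Yui}. The main result of this section is the following.

\begin{prop}\label{prop;main}
Let $G$ be admissible. If some $M_k$ is invertible, then $G$ has a symmetric window or is exceptional.
\end{prop}

In Lemmas \ref{lem;invertible} to \ref{lem;blocks} we assume that some $M_k$ is invertible and that $G$ has no symmetric window.

Let $V=\F^m$, with standard basis $\be_0,\dots,\be_{m-1}$, and let $\iota$ be the map that reverses the coordinates. Put
\[
\bs_n=(c_n,c_{n-1},\dots,c_{n-m+1})^{\mathrm{tr}},\qquad \cS=\{\bs_n:n\ge0\}.
\]
Then $\bs_0=\be_0$, and $0\notin\cS$ because there is no symmetric window. Let $\mu_k\colon V\to V$ raise each coordinate to the $p$-th power and then apply $M_k$. From \eqref{eq;refine} and the symmetry of $H$ we get
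\begin{equation}\label{eq;mu}
\mu_k\bs_n=\bs_{pn+k},\qquad \iota\mu_k\iota=\mu_{p-1-k}.
\end{equation}

\begin{lem}\label{lem;invertible}
All the matrices $M_k$ are invertible.
\end{lem}

\begin{proof}
Suppose $M_k$ is invertible and $k\ge1$. Row $i$ of $M_{k-1}$ is row $i+1$ of $M_k$. Hence $M_{k-1}M_k^{-1}$ has the form
\begin{equation}\label{eq;companion}
(x_0,\dots,x_{m-1})\mapsto\bigl(x_1,\dots,x_{m-1},\ cx_0+\ell(x_1,\dots,x_{m-1})\bigr)
\end{equation}
with $c\in\F$ and $\ell$ linear. The injective map $\mu_k$ permutes the finite set $\cS$, so $\be_0=\mu_k\bs$ for some $\bs\in\cS$. Then $c\,\be_{m-1}=\mu_{k-1}\bs\in\cS$. So $c\neq0$ and $M_{k-1}$ is invertible.

It follows that $M_0$ is invertible. By \eqref{eq;mu} so is $M_{p-1}$, and we descend again from there.
\end{proof}

Let $S=\mu_0\mu_1^{-1}=M_0M_1^{-1}$, and let $c$ be its coefficient in \eqref{eq;companion}. Put $J=\iota S$, so that $J\be_0=c\,\be_0$. Let $\Pi_0$ be the finite group of semilinear maps generated by the $\mu_k$. By \eqref{eq;mu}, $\cS=\Pi_0\be_0$ and $\iota$ normalizes $\Pi_0$. So the group $\Pi=\langle\Pi_0,\iota\rangle$ equals $\Pi_0\cup\Pi_0J$. The set $\cR$ of lines spanned by elements of $\cS$ is therefore a single $\Pi$-orbit. We call these lines \emph{roots}.

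For $0\le i<m$, the vector $S^{-i}\be_0$ has coordinate $1$ in position $i$ and $0$ in all later positions. These vectors form a basis, so the roots span $V$.

A \emph{homology} is an invertible diagonalizable linear map whose fixed space is a hyperplane. That hyperplane is its \emph{axis}, and the remaining eigenline is its \emph{centre}.

\begin{lem}\label{lem;parity}
No root is fixed by $\iota$, and $J$ does not act by $\pm1$ on any root. The map $\sigma=J^2$ is a homology of odd order with centre $\F\be_0$.
\end{lem}

\begin{proof}
If $\iota\bs_n=\pm\bs_n$, then $[n-m+1,n]$ is a symmetric window. Every element of $\cS$ has the form $\bs_{pn+1}$, and $S\bs_{pn+1}=\bs_{pn}$. If $J\bs_{pn+1}=\pm\bs_{pn+1}$, then $[pn-m+1,pn+1]$ is a symmetric window. This proves the first sentence. In particular $c^2\neq1$, and $|\cR|$ is even.

By \eqref{eq;companion}, $J^2$ is the identity modulo $\F\be_0$. So it is a homology, and $J$ acts on its axis with square $1$. Let $o$ be the odd part of the order of $J$. Then $J^o$ has order a power of $2$ and fixes the root $\F\be_0$. Since $|\cR|$ is even, it fixes a second root. If $c^o\neq\pm1$, that root lies in the axis, where $J^o=J$, and $J$ acts on it by $\pm1$. This is impossible, so $c^{2o}=1$.
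\end{proof}

\begin{lem}\label{lem;irreducible}
The only $\Pi$-invariant subspaces of $V$ are $0$ and $V$.
\end{lem}

\begin{proof}
Let $U$ be invariant with $0\neq U\neq V$. Then $U$ contains no root, so $U\cap\F\be_{m-1}=0$. For $k\ge1$, the maps $\mu_{k-1}$ and $S\mu_k$ agree in the first $m-1$ coordinates. So do $\mu_{p-1}S$ and $S\mu_0$, because $h_n=0$ for $n<0$ and for $n>m(p-1)$. Each of these pairs therefore agrees on $U$. Thus on $U$ we have
\[
\mu_k=S^{p-1-k}\mu_{p-1},\qquad \mu_{p-1}S=S^p\mu_{p-1}.
\]
In particular $S|_U$ has the same order as its $p$-th power, so it is semisimple.

Extend scalars to $\overline\F$, and let $\lambda$ be an eigenvalue of $S|_U$. By \eqref{eq;companion} its eigenspace is spanned by $\bx=(1,\lambda,\dots,\lambda^{m-1})^{\mathrm{tr}}$. We have $S^p\mu_{p-1}\bx=\lambda^p\mu_{p-1}\bx$, so $\mu_{p-1}\bx=a\bx$ for some $a$. The first coordinate of $\mu_k\bx=a\lambda^{p-1-k}\bx$ reads $\sum_jh_{k+pj}\lambda^{pj}=a\lambda^{p-1-k}$. Hence
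\[
H\equiv a\sum_{k=0}^{p-1}\lambda^{p-1-k}z^k=a(z-\lambda)^{p-1}\pmod{(z-\lambda)^p}.
\]
But $G$ is squarefree, so the zeros of $H$ have order $(p-1)/2$. This is a contradiction.
\end{proof}

Let $\Gamma\subset\GL(V)$ be the group generated by the conjugates of $\sigma$ in $\Pi$. These conjugates are homologies of odd order, and their centres are exactly the roots.

\begin{lem}\label{lem;blocks}
Either $\Gamma$ is absolutely irreducible, or $G\in\F[z^e]$ for some divisor $e>1$ of $m$.
\end{lem}

\begin{proof}
The socle of the $\Gamma$-module $V$ and the fixed space $V^\Gamma$ are $\Pi$-invariant. By Lemma \ref{lem;irreducible}, $V$ is a direct sum of nontrivial irreducible $\Gamma$-modules $V_j$, say $e$ in number. A homology in $\Gamma$ acts nontrivially on exactly one summand, and that summand contains its centre. So the $V_j$ are pairwise non-isomorphic, $\Pi$ permutes them, and each root lies in one of them.

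If $e=1$, the division algebra $\operatorname{End}_\Gamma V$ preserves the line $\F\be_0$. It is therefore $\F$, and $\Gamma$ is absolutely irreducible.

Suppose $e>1$. The vectors $S^{-i}\be_0$ span $V$, so $S$ permutes the summands in a single cycle, and $e$ divides $m$. Number the summands by $\Z/e\Z$ so that $V_j$ is spanned by the $S^{-i}\be_0$ with $0\le i<m$ and $i\equiv j$. The coordinate $x_{m-1}$ vanishes on $V_j$ unless $j\equiv m-1$. Since $x_i=x_{m-1}\circ S^{-(m-1-i)}$, the coordinate $x_i$ vanishes on $V_j$ unless $j\equiv i$.

Each $\bs_n$ is thus supported on one residue class modulo $e$. As $0\notin\cS$, two consecutive nonzero terms of $(c_n)$ are at distance at most $m$, and this distance must be divisible by $e$. So $G^{-1/2}\in\F[[z^e]]$.
\end{proof}

We need the following case of the classification of finite groups generated by pseudo-reflections. It is due to Wagner \cite{Wagner} and Zalesski\u\i\ and Sere\v zkin \cite{ZS}; see also \cite[\S1]{KM}. An irreducible group generated by homologies of odd order is primitive, because such a homology preserves each block of a system of imprimitivity.

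\begin{lem}\label{lem;wagner}
Let $p$ be odd and $m\ge3$. Let $\Gamma\subset\GL_m(\overline\F)$ be a finite irreducible group generated by homologies of odd order. Up to conjugacy one of the following holds, where $r$ is a power of $p$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\SL_m(r)\subset\Gamma\subset\GL_m(r)$;
\item $\mathrm{SU}_m(r)\subset\Gamma\subset\mathrm{GU}_m(r)$;
\item $p\ge5$, and $\Gamma$ is the reduction of the Shephard--Todd group $G_{25}$ with $m=3$, or of $G_{32}$ with $m=4$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop;main}]
We use induction on $m$. Assume that $G$ has no symmetric window. Then $m\ge2$. By Lemma \ref{lem;invertible}, the curve $y^2=G$ is ordinary.

Suppose $G=G_1(z^e)$ for a divisor $e>1$ of $m$. Then $G_1$ is admissible. The curve $y^2=G_1$ is covered by an ordinary curve, so it is ordinary. By Lemma \ref{lem;amplify}, $G_1$ has no symmetric window. So $G_1$ is exceptional by induction, and hence so is $G$. By Lemma \ref{lem;blocks} we may now assume that $\Gamma$ is absolutely irreducible.

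Suppose $m=2$. We must show that $p\neq3$. Let $\Omega$ be the image of $\langle\iota,J\rangle$ in $\mathrm{PGL}_2(\F)$. Let $T$ and $T'$ be the subgroups of $\Omega$ fixing both eigenlines of $J$ and of $\iota$ respectively. Their orders are prime to $p$. Also $|T|\ge3$, since $c^2\neq1$.

By Lemma \ref{lem;parity}, exactly one eigenline of $J$ is a root, and no eigenline of $\iota$ is a root. So $T$ is its own normalizer and is not conjugate to $T'$. The group $T'$ has index at most $2$ in its normalizer. A nontrivial element of $\Omega$ fixes at most two lines, so distinct conjugates of $T$ and $T'$ meet trivially. Counting their elements gives
\[
1>\Bigl(1-\frac1{|T|}\Bigr)+\frac12\Bigl(1-\frac1{|T'|}\Bigr)\ge\frac54-\frac1{|T|}.
\]
Hence $|T|=3$ and $p\neq3$.

Finally suppose $m\ge3$. We derive a contradiction. If $m$ is odd, put $W=V$ and $\kappa=\iota$. If $m$ is even, let $W$ be the axis of $\sigma$ and put $\kappa=J|_W$. In both cases $d=\dim W$ is odd and $\kappa^2=1$. By Lemma \ref{lem;parity}, $\kappa$ permutes the roots in $W$ and fixes none of them.

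In each case of Lemma \ref{lem;wagner}, $\Gamma$ is transitive on the centres of its homologies, so $\cR$ is the set of all these centres. In case (i) they are the $\F_r$-rational lines, and $W$ is rational. So $W$ contains $(r^d-1)/(r-1)$ roots. In case (ii) they are the non-isotropic lines, and $W$ is nondegenerate. So $W$ contains $r^{d-1}(r^d+1)/(r+1)$ roots. Both numbers are odd, which is a contradiction.

In case (iii) we have $d=3$. There are $12$ roots in $W$, and their homologies act on $W$ as $G_{25}$. The largest normal $3$-subgroup $P$ of $G_{25}$ is extraspecial of order $27$, with scalar centre. The $12$ roots are the eigenlines of the noncentral elements of $P$. They form four triples, one for each subgroup of order $3$ in $P/Z(P)\cong\F_3^2$. The map $\kappa$ normalizes $P$ and preserves the commutator pairing, so it acts on $\F_3^2$ through $\SL_2(\F_3)$. As $\kappa^2=1$, it acts by $\pm1$. It therefore preserves each triple and fixes a root. This is again a contradiction.
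\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}\textup{(ii)}]
The matrix $M_0$ is invertible. Apply Proposition \ref{prop;main} and Lemma \ref{lem;window}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;small}]
The genera of the three quadratic subfields of $k$ add up to $g\le1$. So we may assume that $\F(t,\alpha)$ has genus zero, and then $m\le2$. If $m=1$, then $[0,0]$ is a symmetric window. If $m=2$ and $p\ge5$, then $G$ is exceptional.

If $m=2$ and $p=3$, write $H=G=1+az+bz^2+az^3+z^4$. Then $\det M_0=b$ and $\det M_1=a^2-1$. If both vanished, we would have $G=(1\pm z)^4$, which is not squarefree. So Proposition \ref{prop;main} applies. In all cases we conclude by Lemma \ref{lem;window}.
\end{proof}

\section{Determinants in large characteristic}\label{sec;large}

We now prove Theorem \ref{thm;main}(i). The numbers $\det M_k$ are the values of a Casoratian of solutions of a linear recurrence. We first study this recurrence in characteristic zero.

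Let $C$ be an algebraically closed field of characteristic zero. Let $P=\sum_{j=0}^nP_jz^j\in C[z]$ be squarefree, with $n\ge1$, $P_0=1$ and $P_j=P_{n-j}$. Assume that $P$ is \emph{primitive}, i.e.\ $P\notin C[z^e]$ for all $e>1$. Consider the equation
\begin{equation}\label{eq;recurrence}
\sum_{j=0}^nP_j\,(x-j/2)\,y(x-j)=0 .
\end{equation}
Write it as a system $\mathbf y(x)=U(x)\mathbf y(x-1)$, where $\mathbf y(x)=(y(x),\dots,y(x-n+1))^{\mathrm{tr}}$. Let $\cG\subset\GL_n(C)$ be its difference Galois group over $C(x)$.

Fix $x_0\in C$. We view rational functions and solutions as sequences in $k$, where $x=x_0+k$, and we identify two sequences that agree for large $k$. We use the following facts on systems over $C(x)$ from \cite[Chapters 1 and 4]{vdPS}.
\begin{enumerate}[label=(\alph*)]
\item The Picard--Vessiot ring can be realized as a ring of sequences that contains all solutions. It is a finite product of domains, which $\cG$ permutes transitively. Its idempotents are periodic sequences. Its total ring of fractions has field of constants $C$.
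\item Representations of $\cG$ correspond to the difference modules in the tensor category generated by the system. The group $\cG/\cG^0$ is cyclic. Its characters correspond to equations $y(x)=\zeta y(x-1)$, with $\zeta$ a root of unity.
\item The system is equivalent over $C(x)$ to one with matrix in $\cG(C(x))$.
\end{enumerate}

\begin{lem}\label{lem;galois}
The group $\cG$ is generated by $\cG^0$ and the scalar matrices in $\cG$.
\end{lem}

\begin{proof}
We may assume $n\ge2$. We first show that $\cG$ is irreducible. Identify $x$ with $\theta=z\,d/dz$, and the shift $y(x)\mapsto y(x-1)$ with multiplication by $z$. The operator in \eqref{eq;recurrence} becomes $L=P\theta+\frac12\theta(P)$, which kills $f=P^{-1/2}$.

If $L$ factored over $C(\theta)$, clearing denominators would give $a(\theta)L=L_1L_2$, with nonzero differential operators $L_1,L_2$ of degree less than $n$ in $z$. Either $L_2f=0$, or $L_1$ kills $L_2f\neq0$. A nonzero element of $C(z)f$ is branched at all $n$ roots of $P$. But each $L_i$ has fewer than $n$ singular points in $C^*$. So $L$ is irreducible, and hence so is $\cG$.

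Let $\Sigma$ be the set of roots of $P$. Then $\Sigma^{-1}=\Sigma$. As $P$ is primitive, $\zeta\Sigma\neq\Sigma$ for $\zeta\neq1$. The matrix $U(\infty)$ has $n$ distinct eigenvalues, namely the elements of $\Sigma$. So over $C((1/x))$ the system is a direct sum of equations $y(x)=a_i(x)y(x-1)$, where the $a_i(\infty)$ run through $\Sigma$. The value at infinity is a multiplicative invariant of rank one modules. By (b), the standard representation of $\cG$ is therefore not isomorphic to its twist by any nontrivial character of $\cG/\cG^0$. Since this quotient is cyclic, Clifford theory shows that $\cG^0$ is irreducible. In particular it is reductive.

Next we find a cocharacter of $\cG^0$. We have $\det U(x)=\pm(x-n/2)/x$. The only pole of $U$ is at $0$, and the only pole of $U^{-1}$ is at $n/2$. For a large integer $K$ consider
\[
\Phi=U(\varepsilon+K)\cdots U(\varepsilon-K)\in\GL_n(C((\varepsilon))).
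\]
If $n$ is odd, its elementary divisors are $(\varepsilon^{-1},1,\dots,1)$. If $n$ is even, they are either $(\varepsilon^{-1},1,\dots,1,\varepsilon)$ or all equal to $1$. The image of the residue of $\Phi$ is spanned by $U(K)\cdots U(1)(1,0,\dots,0)^{\mathrm{tr}}$. This vector consists of $n$ consecutive Taylor coefficients of $f$. It is nonzero, since otherwise the recurrence would make $f$ a polynomial. So for even $n$ the first alternative holds.

For large $K$, the equivalence in (c) does not change the elementary divisors of $\Phi$. The Cartan decomposition of $\cG^0(C((\varepsilon)))$ now gives a cocharacter of $\cG^0$. Its weights are $(-1,0,\dots,0)$ for odd $n$, and $(-1,0,\dots,0,1)$ for even $n$.

An irreducible semisimple subgroup of $\SL_n$ normalized by a cocharacter of the first kind is $\SL_n$. One normalized by a cocharacter of the second kind is $\SL_n$, $\mathrm{Sp}_n$ or $\mathrm{SO}_n$. See \cite[Chapter 1]{KatzESDE}. We apply this to the derived group of $\cG^0$. The normalizers of $\SL_n$ and $\mathrm{Sp}_n$ in $\GL_n$ are $C^*\SL_n$ and $C^*\mathrm{Sp}_n$, so in these cases we are done.

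It remains to treat $\mathrm{SO}_n$ with $n$ even. Then $\cG$ consists of orthogonal similitudes. Let $\nu$ be the multiplier, and let $\nu_\infty$ be the value at infinity of the corresponding rank one module. The standard representation is isomorphic to the twist of its dual by $\nu$. So $\Sigma=\nu_\infty\Sigma^{-1}$, which forces $\nu_\infty=1$. The character $\det\cdot\,\nu^{-n/2}$ has order at most $2$, and its value at infinity is $\prod_{s\in\Sigma}s=1$. By (b) it is trivial. Hence $\cG\subset C^*\mathrm{SO}_n$.
\end{proof}

\begin{lem}\label{lem;casoratian}
Let $y_0,\dots,y_{r-1}$ be solutions of \eqref{eq;recurrence} that are linearly independent over $C$. Then their Casoratian $W=\det(y_j(x-i))_{0\le i,j<r}$ does not vanish on any infinite arithmetic progression.
\end{lem}

\begin{proof}
By (a) and Lemma \ref{lem;galois}, the scalars in $\cG$ permute the factors of the Picard--Vessiot ring transitively. They multiply $W$ by nonzero constants. So $W$ is either zero or a non-zero-divisor.

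We exclude $W=0$ by induction on $r$. The Casoratian of $y_0,\dots,y_{r-2}$ is a unit in the total ring of fractions. If $W=0$, that ring contains elements $a_j$ with
\[
y_{r-1}(x-i)=\sum_{j<r-1}a_j\,y_j(x-i)\qquad(0\le i<r).
\]
They are determined by the first $r-1$ of these equations, and also by the last $r-1$. So they are shift invariant and lie in $C$. This contradicts independence.

If $W$ vanished on a progression, a finite product of its shifts would be zero. This is impossible for a non-zero-divisor.
\end{proof}

\begin{prop}\label{prop;large}
For every $m\ge1$ there is $p_1(m)$ with the following property. Let $p\ge p_1(m)$, and let $G$ be admissible of degree $2m$ over a finite field $\F$ of characteristic $p$. If $G\notin\F[z^e]$ for every divisor $e>1$ of $m$, then some $M_k$ is invertible.
\end{prop}

\begin{proof}
Let $p>2m$. The polynomial $H$ is killed by $L=G\theta+\frac12\theta(G)$. So the sequences $y_j(k)=h_{k+pj}$, $0\le j<m$, satisfy \eqref{eq;recurrence} with $P=G$ and $x=k$. Their Casoratian at $k$ is $\det M_k$.

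We claim that they are linearly independent on any $2m$ consecutive integers in $[0,p-1]$. Suppose $\sum a_jy_j$ vanishes on such a set. The extreme coefficients of the recurrence are $k$ and $k-m$, so this combination vanishes on all of $[1-m,p-1]$. Hence
\[
H\sum_ja_jz^{-pj}=Z_-+Z_+,
\]
where the exponents of $Z_-$ lie in $[-p(m-1),-m]$ and those of $Z_+$ lie in $[p,m(p-1)]$. The two supports are more than $2m$ apart, so $LZ_\pm=0$.

Thus $Z_\pm/H$ is a $p$-th power. Its poles outside $\{0,\infty\}$ have order less than $p$, so it is a Laurent polynomial. The exponents of $Z_\pm$ span less than $\deg H$, which forces $Z_\pm=0$. This proves the claim.

Suppose the proposition fails for infinitely many $p$. Choose a counterexample for each, and pass to a non-principal ultraproduct $C$ of the fields $\overline\F_p$. It is algebraically closed of characteristic zero. We obtain an admissible $G\in C[z]$ which is not in $C[z^e]$ for any divisor $e>1$ of $m$. We also obtain solutions $y_0,\dots,y_{m-1}$ of its recurrence. They are independent on any $2m$ consecutive nonnegative integers, and their Casoratian vanishes for all $k\ge0$.

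If $G$ is primitive, this contradicts Lemma \ref{lem;casoratian}. Otherwise $m$ is odd and $G=P(z^2)$ with $P$ primitive. Then $y_j$ is supported on $k\equiv j\pmod 2$. The sequences $k\mapsto y_j(2k)$ for even $j$ are independent solutions of \eqref{eq;recurrence} for $P$, with $x_0=0$. The sequences $k\mapsto y_j(2k-1)$ for odd $j$ are independent solutions with $x_0=-1/2$.

The product of these two Casoratians is, up to sign, the original Casoratian at $2k$, so it is zero. Apply (a) to the direct sum of the two systems. One of the two Casoratians must vanish on an arithmetic progression. This again contradicts Lemma \ref{lem;casoratian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}\textup{(i)}]
Let $p_0(g)=\max\{p_1(m'):m'\le g+1\}$. Write $G=G_1(z^e)$, where $e$ is the largest possible divisor of $m$. By Propositions \ref{prop;large} and \ref{prop;main}, $G_1$ has a symmetric window or is exceptional. By Lemma \ref{lem;amplify} the same holds for $G$. Now apply Lemma \ref{lem;window}.
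\end{proof}

\section{Algebraic series and typical quadratic fields}

In this section $p$ is any prime, and we prove Theorem \ref{thm;typical}. Every $\gamma\in\K$ can be written uniquely as
\[
\gamma=\sum_{j=0}^{q-1}t^j(\Lambda_j\gamma)^q
\]
with $\Lambda_j\gamma\in\K$. The maps $\Lambda_j$ are $\F$-linear. Let $\res\gamma$ be the coefficient of $t^{-1}$ in $\gamma$. The finiteness statement in the next lemma is Christol's theorem \cite{Christol}.

\begin{lem}\label{lem;christol}
Let $\beta\in\K$ be algebraic over $\F(t)$, of degree prime to $p$ and of trace zero. Then $\beta$ lies in a finite $\F$-subspace $V\subset\K$ which is stable under all $\Lambda_j$ and satisfies $V\cap\F(t)=0$.
\end{lem}

\begin{proof}
The extension $k=\F(t,\beta)$ is separable. So if $(\omega_i)$ is a basis of $k$ over $\F(t)$, then $(\omega_i^q)$ is also a basis. Write $\omega_i=\sum_la_{il}\omega_l^q$ and $\beta=\sum_ib_i\omega_i$. After dividing all $\omega_i$ by a suitable polynomial, we may assume that the $a_{il}$ and $b_i$ are polynomials, say of degree at most $h$.

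We have $\Lambda_j(b\omega_i)=\sum_l\Lambda_j(ba_{il})\omega_l$. So the finite space of all $\sum b_i'\omega_i$ with $b_i'\in\F[t]$ and $\deg b'_i\le h$ is stable under the $\Lambda_j$. The trace of $k/\F(t)$ commutes with the $\Lambda_j$. Let $V$ be the trace zero part of this space. It meets $\F(t)$ trivially, because $p$ does not divide $[k:\F(t)]$.
\end{proof}

We also use a special case of the function field version of Weyl's theorem, proved by L\^e, Liu and Wooley. Fix a nontrivial additive character $\psi$ of $\F$.

\begin{lem}[\cite{LLW}]\label{lem;weyl}
Let $f\in\K[x]$ have degree prime to $p$ and leading coefficient outside $\F(t)$. Then
\[
\lim_{d\to\infty}q^{-d}\sum_{\deg X<d}\psi(\res f(X))=0 .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm;typical}]
By Lemma \ref{lem;reduce} we may assume that $\beta$ has trace zero. Take $V$ as in Lemma \ref{lem;christol}. Let $D_n$ be the monic polynomial of degree $n$ with $D_n(u+u^{-1})=u^n+u^{-n}$. Put
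\[
\mathcal A_n=\{X\in\F[t]:\res(D_n(X)\gamma)=0\text{ for all }\gamma\in V\}.
\]

Let $X\in\mathcal A_n$ be nonconstant, and write $X=u+u^{-1}$ with $|u|>1$. Let $N$ be a power of $q$, and put $Q=D_n(X)^N=D_{nN}(X)$. Since
\[
uQ-D_{nN+1}(X)=u^{1-nN}-u^{-1-nN},
\]
we have $|Q|\,\|Qu\|\le|X|$. We can also write $\beta=\sum_{0\le j<N}t^j\gamma_j^N$ with $\gamma_j\in V$. As $\|D_n(X)\gamma_j\|\le q^{-2}$, this gives $\|Q\beta\|\le q^{-N}$. Therefore
\[
|Q|\,\|Qu\|\,\|Q\beta\|\le|X|\,|Q|^{-1/(n\deg X)}.
\]
By Lemma \ref{lem;reduce}, $(\alpha,\beta)$ is VWMA for every $\alpha\in k_X$.

It remains to show that $\bigcup_n\mathcal A_n$ has density one. The indicator function of $\mathcal A_n$ is
\[
|V|^{-1}\sum_{\gamma\in V}\psi(\res(\gamma D_n(X))).
\]
Let $n\neq n'$ be prime to $p$, and let $\gamma,\gamma'\in V$ be not both zero. Then Lemma \ref{lem;weyl} applies to $\gamma D_n+\gamma'D_{n'}$. So $\mathcal A_n$ has density $|V|^{-1}$, and $\mathcal A_n\cap\mathcal A_{n'}$ has density $|V|^{-2}$.

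Take $r$ such sets. By Chebyshev's inequality, the complement of their union has upper density at most $|V|/r$. Let $r\to\infty$.
\end{proof}

\end{document}
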